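\documentclass{article}
\usepackage{amsmath,amssymb,times}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\E}{\mathrm{E}}
\newcommand{\Var}{\mathrm{Var}}
\newcommand{\Prob}{\mathbf{Pr}}
\newcommand{\sH}{\mathsf{H}}
\newcommand{\sI}{\mathsf{I}}
\newcommand{\pf}{\noindent\textbf{Proof:}\ }

\begin{document}

\title{The Limit of Compressed Counting:\\ Mergeable Sketches Need $1.98/\epsilon^2$ Bits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\textbf{Counting} the distinct elements of a stream with relative standard error $\epsilon$ takes $\Theta(1/\epsilon^2)$ bits, and sketches are compared by the constant in this bound. We determine the optimal constant for {\em mergeable} sketches, in which the state of a union is a function of the states of its parts. Every such sketch needs $(G^*-o(1))/\epsilon^2$ bits, where
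\[
G^*=\frac{6}{\pi^2\log 2}\Big(1+\sum_{k\ge1}\frac1k\log\Big(1+\frac1k\Big)\Big)=1.98016\ldots
\]
This proves a conjecture of Pettie and Wang, who attained $G^*$ and proved it optimal for the subclass of {\em linearizable} sketches. We assume nothing about the hash functions, the encoding, or the estimator.

The underlying result is a sharp inequality between the Shannon entropy and the Fisher information of an arbitrary mergeable sketch. Its only extremizers are bitmaps of the Flajolet--Martin type. The proof bounds both quantities through the probability that a given element can still change the state, and then applies an aging property from reliability theory.

The same constant is optimal for every frequency moment $F_{(\alpha)}$ with $0\le\alpha\le1$, when repeated deliveries of an update must be ignored. It is attained by skewed stable random projections reduced to one bit each.

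Finally, we consider estimators that see the whole history of the sketch. The constant $1.628\ldots$ of the best known martingale estimator cannot be improved on top of any mergeable sketch. No duplicate-insensitive sketch, mergeable or not, goes below $\pi^2/(12\log2)=1.186\ldots$
\end{abstract}

\section{Introduction}

This paper asks how few bits suffice for {\em counting}. For a non-negative signal $A$ presented as a stream, the quantity to be counted is the frequency moment
\[
F_{(\alpha)}=\sum_{i=1}^D A[i]^\alpha,\qquad 0\le\alpha\le1 .
\]
With the convention $0^0=0$, $F_{(0)}$ is the number of distinct keys.

Li's {\em Compressed Counting} \cite{Li} estimates moments from maximally skewed stable projections. That paper compares estimators by their exact variance factors, on the ground that an optimal order of growth says little until the constant is known. Work on $F_{(0)}$ takes the same view, and its figure of merit is the product of memory and relative variance. This product is about $6.5$ for HyperLogLog \cite{HLL} with six-bit registers and about $3.7$ for ExaLogLog \cite{Ertl}. It is about $1.98$ for an entropy-coded version of the bitmap of Flajolet and Martin \cite{FM,Lang,PW}. We prove that no mergeable sketch improves on the last number.

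Throughout, $\log$ is the natural logarithm, and $C$ denotes absolute constants that may change from line to line.

\subsection{The Data Model}

There is a finite universe $\Omega$ of {\em records}. A record $z$ has a key $i(z)\in\{1,\dots,D\}$ and an integer increment $w(z)\ge1$. Every key has at least one record with increment $1$. A stream delivers records in any order, possibly more than once. If $S\subseteq\Omega$ is the set of delivered records, the signal is
\[
A[i]=\sum_{z\in S:\ i(z)=i}w(z).
\]
We put $U=\sum_{z\in\Omega}w(z)$, so that $1\le F_{(\alpha)}\le U$ for non-empty $S$.

With one record per key this is the classical distinct elements problem. In general it is the cash register model with retransmissions, as used for aggregation over several network paths \cite{Nath}.

\subsection{Mergeable Sketches}

A sketch first draws a random {\em seed}, which is not charged to its memory. The seed determines a map $\sigma$ from subsets of $\Omega$ to {\em states}, a prefix-free binary code for the states, and an estimate $\hat F$ for each state.

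The sketch is {\em mergeable} if, for every seed, $\sigma(S\cup S')$ is a function of $\sigma(S)$ and $\sigma(S')$. Equivalently, the state can be updated one record at a time, and it depends neither on the order of the records nor on repetitions. This is the commutative, idempotent model of \cite{PW}. It contains all the sketches for $F_{(0)}$ named above.

The {\em memory} of the sketch is the maximum over $S$ of the expected code length of $\sigma(S)$. A lower bound on it also applies to sketches of fixed size. The sketch has {\em error} $\epsilon$ if
\[
\E\big(\hat F-F_{(\alpha)}\big)^2\le\epsilon^2F_{(\alpha)}^2\qquad\text{for every }S\subseteq\Omega .
\]
The estimator may be biased.

\subsection{The Entropy and the Fisher Information of a Sketch}

Let each $z\in\Omega$ arrive at the times of an independent Poisson process of rate $\mu_z>0$. Let $S_t$ be the set that has arrived by time $t$, and let $X_t=\sigma(S_t)$. For a fixed seed write $p_t(x)=\Prob(X_t=x)$ and
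\[
H(t)=-\sum_xp_t(x)\log p_t(x),\qquad I(t)=t^2\sum_x\frac{\dot p_t(x)^2}{p_t(x)} .
\]
For a random seed, $H$ and $I$ are the averages of these quantities. The entropy $H$ is the cost of storing the state. The Fisher information $I$ about $\log t$ limits the relative accuracy of an estimator. A finite-state sketch on a continuous hash space also fits this description: group the hash values $z$ by the state $\sigma(\{z\})$.

A {\em bitmap} is a sketch that records exactly which of several disjoint {\em cells} of $\Omega$ the set $S$ meets. A cell of total rate $\mu$ is empty with probability $e^{-x}$, where $x=\mu t$. It contributes $h(e^{-x})$ to $H(t)$, where $h$ is the binary entropy in nats, and $x^2/(e^x-1)$ to $I(t)$. Over all scales, every cell therefore contributes
\[
H_0=\int_0^\infty h(e^{-x})\frac{dx}x=1+\sum_{k\ge1}\frac1k\log\Big(1+\frac1k\Big),\qquad
I_0=\int_0^\infty\frac{x^2}{e^x-1}\frac{dx}x=\frac{\pi^2}6 .
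\]
The series comes from expanding $\log(1-e^{-x})$ and using Frullani's integral. We write
\[
c=H_0/I_0=1.3725\ldots,\qquad G^*=c/\log2=1.98016\ldots
\]

\subsection{Comparisons with Previous Studies}

The order of growth for $F_{(0)}$ is known. The lower bound $\Omega(1/\epsilon^2)$ of \cite{IW,Woodruff} is matched in \cite{KNW}, up to an additive term in $\log D$ that is needed when the seed is stored. Nearly matching algorithms for $0<\alpha<1$ appear in \cite{Cohen17,JW}. The lower bounds come from communication complexity and do not identify the constant.

Entropy coding of the Flajolet--Martin bitmap was studied in \cite{SM,Lang}. Pettie and Wang \cite{PW} introduced the ratio of entropy to Fisher information, averaged over $\log t$, which they called the {\em Fish number}. They computed $H_0$ and $I_0$ and built a sketch, Fishmonger, that attains $G^*$. They also proved that $G^*$ is optimal for {\em linearizable} sketches, and conjectured that it is optimal for all mergeable sketches.

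In a linearizable sketch the cells can be ordered so that each cell either reports whether it was hit, or is masked by the earlier cells. Both $H$ and $I$ then split by the chain rule. A general mergeable sketch is an arbitrary finite semilattice and has no such order. Examples are sketches with overlapping cells, and sketches that store the linear span or the convex hull of the hashed elements. To our knowledge the conjecture has remained open for this general class. Our argument splits $H$ and $I$ along the time of arrival, and needs no order on the cells.

The upper bound in this paper is not new in substance. For $\alpha=0$ it is Fishmonger. Cohen \cite{Cohen17} reduced concave statistics, including $F_{(\alpha)}$, to distinct counting, and Pettie and Wang \cite{PWLevy} obtained such reductions from L\'evy processes. We include a short version based on Li's projections, so that both bounds are proved in one model.

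The martingale estimators of Ting \cite{Ting} and Cohen \cite{CohenHIP} use the history of a sketch and give up mergeability. Pettie, Wang and Yin \cite{PWY} reached the constant $H_0/(2\log2)\approx1.63$ in this way, and proved it optimal for linearizable sketches. Section \ref{sec_seq} removes that restriction as well.

\subsection{Two Main Theorems}

\begin{theorem}[The optimal memory]\label{thm_bits}
Let $0\le\alpha\le1$, $0<\epsilon\le1/2$ and $\epsilon^2D\ge2$. The infimum $B$ of the memory over all mergeable sketches for $F_{(\alpha)}$ with error $\epsilon$ satisfies
\[
\frac{G^*}{\epsilon^2}\Big(1-2\epsilon-\frac{C}{\log(\epsilon^2D)}\Big)\ \le\ B\ \le\ \frac{G^*+o(1)}{\epsilon^2}+\log_2\log U ,
\]
where $o(1)\to0$ as $\epsilon\to0$, uniformly in the other parameters. In particular, $B=(G^*+o(1))/\epsilon^2$ whenever $\log\log U\ll1/\epsilon^2\ll D$.
\end{theorem}

A condition of the form $1/\epsilon^2=O(D)$ is necessary, since $D$ bits count distinct keys exactly. At $\epsilon=1\%$ the leading term is about $19{,}800$ bits.

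\begin{theorem}[The Fisher--Shannon inequality]\label{thm_fs}
For every mergeable sketch and all rates $\mu_z$,
\begin{equation}\label{eqn_global}
\int_0^\infty H(t)\frac{dt}t\ \ge\ c\int_0^\infty I(t)\frac{dt}t .
\end{equation}
For a fixed seed, equality holds if and only if the sketch is a bitmap, up to renaming its states. Moreover, for all $0<a<b$,
\begin{equation}\label{eqn_local}
c\int_a^bI(t)\frac{dt}t\ \le\ \int_a^bH(t)\frac{dt}t+C\max_{a/2\le t\le b}H(t).
\end{equation}
\end{theorem}

The last term of (\ref{eqn_local}) does not grow with the length of the window. Th Fish number over a long range of scales is thus at least $G^*$ in the limit, which is the conjecture of \cite{PW}. No scale invariance is assumed.

For $\alpha>0$ the lower bound relies on the requirement that repeated deliveries be ignored. If every update arrives exactly once, a counter computes $F_{(1)}$, and the variance of Li's estimators vanishes as $\alpha\to1$. Theorem \ref{thm_bits} shows that this gain disappears once the merged streams may overlap.

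\subsection{Paper Organization}

Section \ref{sec_fs} proves Theorem \ref{thm_fs} by reducing it to an inequality for one function of one variable. Section \ref{sec_bits} derives Theorem \ref{thm_bits}. Section \ref{sec_seq} treats sketches that are not mergeable. The longer proofs are in the appendices.

\section{The Fisher--Shannon Inequality}\label{sec_fs}

Fix the seed. For a state $x=\sigma(S)$ write $x\oplus z=\sigma(S\cup\{z\})$. Then $X_t$ is a finite Markov chain that moves from $x$ to $x\oplus z$ at rate $\mu_z$.

Call $z$ {\em free} in $x$ if $x\oplus z\ne x$, as in the area pictures of \cite{Ting,PW}. Mergeability gives two properties:
\begin{equation}\label{eqn_free}
z\text{ is not free in }x\oplus z;\qquad\text{if $z$ is not free in $x$, it is not free in any }x\oplus y .
\end{equation}
Records that are not free in $\sigma(\emptyset)$ never affect the state, and we discard them. Each remaining record has a {\em survival function}
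\[
f_z(t)=\Prob(z\text{ is free in }X_t).
\]
It is smooth, positive and strictly decreasing, with $f_z(0)=1$ and $f_z(t)\le e^{-\mu_zt}$.

For such a function $f$, define
\[
\sI_f(t)=\frac{t^2}{\int_0^tds/f(s)},\qquad
\sH_f(t)=\int_0^tf(s)\log\frac{f(s)}{f(s)-f(t)}\,ds .
\]
For $f(s)=e^{-s}$ these are $t^2/(e^t-1)$ and $h(e^{-t})$, the contributions of one cell. The first two lemmas bound an arbitrary sketch by these functionals, whatever the dependence between its records.

\begin{lemma}\label{lem_fisher}
$I(t)\le\sum_z\mu_z\,\sI_{f_z}(t)$ for all $t>0$.
\end{lemma}
\pf See Appendix \ref{app_fisher}. $\Box$

\begin{lemma}\label{lem_entropy}
$H(t)\ge\sum_z\mu_z\,\sH_{f_z}(t)\ge t\sum_z\mu_zf_z(t)$ for all $t>0$.
\end{lemma}
\pf See Appendix \ref{app_entropy}. $\Box$

\medskip
Not every decreasing function is a survival function. The sets $S$ for which $z$ is free in $\sigma(S)$ are closed under taking subsets, so $f_z$ is the reliability of a monotone system with exponential components. Such systems have an increasing failure rate on average, by a theorem of Birnbaum, Esary and Marshall \cite{BEM}. We recall the short proof.

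\begin{lemma}\label{lem_ifra}
$f_z(\theta t)\ge f_z(t)^\theta$ for $0<\theta\le1$.
\end{lemma}
\pf We prove the inequality for $\Prob(S_t\in\mathcal D)$, where $\mathcal D$ is any family closed under taking subsets, by induction on $|\Omega|$. The empty universe is trivial. Fix $y\in\Omega$ and put $q=e^{-\mu_yt}$. Let $u\ge v$ be the probabilities that $S_t\in\mathcal D$ given $y\notin S_t$ and given $y\in S_t$. By induction,
\[
\Prob(S_{\theta t}\in\mathcal D)\ge v^\theta+(qu)^\theta-(qv)^\theta\ge\big(v+qu-qv\big)^\theta=\Prob(S_t\in\mathcal D)^\theta .
\]
The second step uses the concavity of $x^\theta$ and $qv\le v$. $\Box$

\medskip
The functional $\sH_f$ is convex in $f$, and $\sI_f$ is concave. We replace both by their tangents at $e^{-s}$. Put
\[
\ell(v)=-\log(1-e^{-v}),\qquad\beta(v)=\frac v{e^v-1},\qquad
M(s)=\frac1s\Big(\int_0^\infty\frac{\beta(v)}{s+v}\,dv-\ell(s)\Big),
\]
\[
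K_H(s)=1+M(s)+\int_0^\infty\frac{\ell(v)}{s+v}\,dv,\qquad
K_I(s)=e^{2s}\int_s^\infty\frac{t\,dt}{(e^t-1)^2}.
\]

\begin{lemma}\label{lem_tangent}
Let $f$ be smooth, positive and strictly decreasing, with $f(0)=1$ and $f(s)\le\Gamma e^{-s}$ for some constant $\Gamma$. There is a function $\Lambda_f(t)\le\min\{\sH_f(t),\,2\Gamma h(e^{-t})\}$ such that
\begin{align}
\int_0^\infty\Lambda_f(t)\frac{dt}t&=H_0+\int_0^\infty\big(f(s)-e^{-s}\big)K_H(s)\,ds.\label{eqn_tanH}\\
\intertext{Also,}
\int_0^\infty\sI_f(t)\frac{dt}t&\le I_0+\int_0^\infty\big(f(s)-e^{-s}\big)K_I(s)\,ds.\label{eqn_tanI}
\end{align}
\end{lemma}
\pf See Appendix \ref{app_tangent}. $\Box$

\begin{lemma}\label{lem_sign}
The function $K_H$ decreases strictly from $+\infty$ to $1$. The function $K=K_H-cK_I$ has exactly one zero $s_0$. It is positive on $(0,s_0)$ and negative on $(s_0,\infty)$.
\end{lemma}
\pf See Appendix \ref{app_sign}. $\Box$

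\medskip
We now choose a time unit for each record, so that its survival function crosses the exponential exactly where $K$ changes sign. Comparisons of this kind are standard in reliability theory \cite{BP}.

\medskip
\noindent\textbf{Proof of Theorem \ref{thm_fs}:}\ Define $\tau_z$ by $f_z(s_0\tau_z)=e^{-s_0}$, and let $f(s)=f_z(\tau_zs)$. Lemma \ref{lem_ifra} gives
\[
f(s)\ge e^{-s}\quad(s\le s_0),\qquad f(s)\le e^{-s}\quad(s\ge s_0).
\]
Hence Lemma \ref{lem_tangent} applies with $\Gamma=e^{s_0}$. By Lemma \ref{lem_sign}, $(f(s)-e^{-s})K(s)\ge0$ for every $s$. Since $H_0=cI_0$,
\begin{equation}\label{eqn_one}
\int_0^\infty\Lambda_f(t)\frac{dt}t-c\int_0^\infty\sI_f(t)\frac{dt}t\ \ge\ \int_0^\infty\big(f(s)-e^{-s}\big)K(s)\,ds\ \ge\ 0 .
\end{equation}
Both functionals scale in the same way: $\sH_{f_z}(t)=\tau_z\sH_f(t/\tau_z)$ and $\sI_{f_z}(t)=\tau_z\sI_f(t/\tau_z)$. As $\Lambda_f\le\sH_f$, we obtain
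\[
\int_0^\infty\sH_{f_z}(t)\frac{dt}t\ \ge\ c\int_0^\infty\sI_{f_z}(t)\frac{dt}t .
\]
Multiply by $\mu_z$, sum over $z$, and apply Lemmas \ref{lem_fisher} and \ref{lem_entropy}. Averaging over the seed gives (\ref{eqn_global}). The boundary terms in (\ref{eqn_local}) and the case of equality are treated in Appendix \ref{app_local}. $\Box$

\section{The Optimal Memory}\label{sec_bits}

\subsection{The Lower Bound}

Keep one record of increment $1$ for each key, so that $F_{(\alpha)}=|S|$ for every $\alpha$. Give each of these $D$ records the rate $1/D$. Put
\begin{equation}\label{eqn_window}
a=\sqrt D/\epsilon,\qquad b=D,\qquad L=\log(b/a)=\tfrac12\log(\epsilon^2D).
\end{equation}
A biased estimator can beat the Cram\'er--Rao bound at one scale, but not on average over many scales.

\begin{lemma}\label{lem_cr}
If the sketch has error $\epsilon\le1/2$, then
\[
\frac1L\int_a^bI(t)\frac{dt}t\ \ge\ \frac1{\epsilon^2}\Big(1-2\epsilon-\frac CL\Big).
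\]
\end{lemma}
\pf See Appendix \ref{app_cr}. $\Box$

\medskip
If the memory is $B$, Shannon's bound for prefix-free codes gives $H(t)\le B\log2$ for all $t$. By (\ref{eqn_local}),
\[
c\int_a^bI(t)\frac{dt}t\le(L+C)\,B\log2 .
\]
Together with Lemma \ref{lem_cr}, this proves the lower bound in Theorem \ref{thm_bits}.

\subsection{One-Bit Skewed Stable Projections}

Fix an integer $m$ and put $\rho_j=e^{-j/m}$ for $j\in\mathbb Z$. For $0<\alpha\le1$, let $r_{ij}$ be independent positive stable variables with $\E e^{-tr_{ij}}=e^{-t^\alpha}$. For $\alpha<1$ these are the projection entries of \cite{Li}, up to scale; for $\alpha=1$ they equal $1$. Let $\xi_{zj}$ be independent standard exponential variables. The state is the sequence of bits
\[
Y_j=1\quad\Longleftrightarrow\quad\xi_{zj}\le\rho_j^{1/\alpha}\,r_{i(z)j}\,w(z)\ \text{ for some }z\in S .
\]
For $\alpha=0$, use one exponential variable per key and bit, with the test $\xi_{i(z)j}\le\rho_j$. States merge by bitwise OR. The bits are independent, and
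\begin{equation}\label{eqn_bits}
\Prob(Y_j=0)=\exp\big(-\rho_jF_{(\alpha)}\big).
\end{equation}
For $\alpha>0$ this holds because the left side equals $\E\exp\big(-\rho_j^{1/\alpha}\sum_ir_{ij}A[i]\big)$.

\begin{lemma}\label{lem_upper}
As $m\to\infty$, uniformly in the input, the maximum likelihood estimator for (\ref{eqn_bits}) has relative mean squared error $(1+o(1))/(mI_0)$. The state has a prefix-free code of expected length at most $(1+o(1))mH_0/\log2+\log_2\log U$.
\end{lemma}
\pf See Appendix \ref{app_upper}. $\Box$

\medskip
Taking $m=(1+o(1))/(I_0\epsilon^2)$ proves the upper bound in Theorem \ref{thm_bits}.

\section{The Sequential Sketches}\label{sec_seq}

This section concerns distinct counting on a single stream. A {\em sequential sketch} is, for each seed, a state machine in which a key that has already occurred never changes the state. The state may depend on the order of first occurrences. Memory and error are defined as before, with streams in place of sets.

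We let the estimator see, free of charge, the list of all states visited, with consecutive repetitions removed. The martingale estimators of \cite{Ting,CohenHIP} are functions of this list.

\begin{theorem}\label{thm_seq}
Let $0<\epsilon\le1/2$ and $\epsilon^2D\ge2$. A sequential sketch whose list of states yields error $\epsilon$ has memory at least
\[
\frac{G}{\epsilon^2}\Big(1-2\epsilon-\frac{C}{\log(\epsilon^2D)}\Big),\qquad G=\frac{\pi^2}{12\log2}=1.186\ldots
\]
If the sketch itself is mergeable, the bound holds with $G=H_0/(2\log2)=1.628\ldots$
\end{theorem}
\pf See Appendix \ref{app_seq}. $\Box$

\medskip
The second constant is the one attained in \cite{PWY}. We do not claim that the first is attained.

\section{Conclusion}

The memory needed for mergeable counting is $(1.98016\ldots+o(1))/\epsilon^2$ bits, for distinct elements and for every moment $F_{(\alpha)}$ with $\alpha\le1$. An entropy-coded bitmap attains it, and bitmaps are the only sketches with equality in the underlying inequality. New mergeable designs can still improve the running time and the lower-order terms.

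Three questions remain outside our results. For sequential sketches, the optimal constant lies between $1.186\ldots$ and $1.628\ldots$ For $0<\alpha<1$ without repeated deliveries, the constant should depend on $\alpha$, and we have not determined it. Finally, our proof does not cover summaries that are mergeable only in the weaker sense of \cite{Agarwal}, where the state may depend on the order of the merges.

\appendix

\section{Proof of Lemma \ref{lem_fisher}}\label{app_fisher}

For a function $g$ on states, put $\nabla_zg(x)=g(x\oplus z)-g(x)$. The chain has generator $\mathcal Q=\sum_z\mu_z\nabla_z$. Fix $t$ and let $g_s=e^{(t-s)\mathcal Q}g$, so that $g_s(X_s)=\E[g(X_t)\mid X_s]$. The derivative of $\E g_s(X_s)^2$ in $s$ is $\E[\mathcal Q(g_s^2)-2g_s\mathcal Qg_s](X_s)$. This gives the usual variance identity
\begin{equation}\label{eqn_var}
\Var\,g(X_t)=\int_0^t\sum_z\mu_z\,\E\big(\nabla_zg_s(X_s)\big)^2\,ds .
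\end{equation}
The sketch is mergeable, so the operators $\nabla_z$ commute with one another and hence with $\mathcal Q$. Therefore
\[
d_z:=\E\,\nabla_zg_s(X_s)=\E\,\nabla_zg(X_t)
\]
does not depend on $s$. The variable $\nabla_zg_s(X_s)$ vanishes unless $z$ is free in $X_s$. By Cauchy--Schwarz its second moment is at least $d_z^2/f_z(s)$. Thus
\[
\Var\,g(X_t)\ge\sum_z\mu_zd_z^2\int_0^t\frac{ds}{f_z(s)} .
\]
Since $\sum_x\dot p_t(x)g(x)=\sum_z\mu_zd_z$, a second use of Cauchy--Schwarz gives
\[
\Big(t\sum_x\dot p_t(x)g(x)\Big)^2\le\Var\,g(X_t)\sum_z\mu_z\,\sI_{f_z}(t).
\]
Take $g=t\dot p_t/p_t$. The left side is then $I(t)^2$, and the variance is $I(t)$.

\section{Proof of Lemma \ref{lem_entropy}}\label{app_entropy}

Fix $t$. Let $P_s(x,\cdot)$ be the law of $X_t$ given $X_s=x$, and put
\[
\Phi(s)=\E\sum_yP_s(X_s,y)\log P_s(X_s,y).
\]
This function is continuous on $[0,t]$, with $\Phi(0)=-H(t)$ and $\Phi(t)=0$. For $s<t$, we have $P_s(x,y)>0$ exactly when $y$ is reachable from $x$, so we may differentiate. With $\partial_sP_s=-\mathcal QP_s$ and $x=X_s$,
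\[
\Phi'(s)=\sum_z\mu_z\,\E\sum_y\Big[P_s(x\oplus z,y)\log\frac{P_s(x\oplus z,y)}{P_s(x,y)}-P_s(x\oplus z,y)+P_s(x,y)\Big].
\]
The last two terms cancel in the sum over $y$. Hence
\begin{equation}\label{eqn_KL}
H(t)=\int_0^t\sum_z\mu_z\,\E\,\mathrm{KL}\big(P_s(X_s\oplus z,\cdot)\,\big\|\,P_s(X_s,\cdot)\big)\,ds .
\end{equation}

Let $\mathcal N_z$ be the set of states in which $z$ is not free, and let $q=1-P_s(X_s,\mathcal N_z)$. By (\ref{eqn_free}), the first law in (\ref{eqn_KL}) is supported on $\mathcal N_z$. The divergence is therefore at least $-\log(1-q)$. Equality holds only if the first law is the second law conditioned on $\mathcal N_z$.

Again by (\ref{eqn_free}), $q=0$ unless $z$ is free in $X_s$. Also $\E q=f_z(t)$. Jensen's inequality on the event that $z$ is free in $X_s$ gives
\[
\E[-\log(1-q)]\ \ge\ -f_z(s)\log\Big(1-\frac{f_z(t)}{f_z(s)}\Big)\ \ge\ f_z(t).
\]
Substituting in (\ref{eqn_KL}) proves both inequalities. The proof used only (\ref{eqn_free}), and not commutativity.

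\section{Proof of Lemma \ref{lem_tangent}}\label{app_tangent}

By Cauchy--Schwarz, $(e^t-1)^2\le\int_0^tds/f(s)\cdot\int_0^tf(s)e^{2s}ds$. Hence
\[
\int_0^\infty\sI_f(t)\frac{dt}t\le\int_0^\infty\frac{t}{(e^t-1)^2}\int_0^tf(s)e^{2s}\,ds\,dt=\int_0^\infty f(s)K_I(s)\,ds .
\]
For $f(s)=e^{-s}$ there is equality, and the value is $I_0$. This proves (\ref{eqn_tanI}).

For positive $u,v,\lambda$ we have $u\log(u/v)\ge u\log\lambda+u-\lambda v$, with equality when $\lambda=u/v$. Apply this with $u=f(s)$, $v=f(s)-f(t)$ and $\lambda=1/(1-e^{s-t})$. It gives $\sH_f\ge\Lambda_f$, where
\begin{equation}\label{eqn_Lambda}
\Lambda_f(t)=tf(t)+\int_0^tf(s)\ell(t-s)\,ds-\int_0^t\frac{f(s)-f(t)}{e^{t-s}-1}\,ds .
\end{equation}
For $f(s)=e^{-s}$ there is equality, and
\[
\Lambda_f(t)=\sH_f(t)=\int_0^te^{-s}\ell(t-s)\,ds=\int_{e^{-t}}^1\log\frac{y}{y-e^{-t}}\,dy=h(e^{-t}).
\]
For general $f$, drop the last term of (\ref{eqn_Lambda}) and use $f\le\Gamma e^{-s}$ and $te^{-t}\le h(e^{-t})$. This shows $\Lambda_f(t)\le2\Gamma h(e^{-t})$. It also shows that the first two terms of (\ref{eqn_Lambda}) are integrable against $dt/t$. By Tonelli's theorem they contribute
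\[
\int_0^\infty f(s)\Big(1+\int_0^\infty\frac{\ell(v)}{s+v}\,dv\Big)ds .
\]

For the last term, write $f(s)-f(t)=\int_s^t(-f'(r))\,dr$ and use $\ell'(v)=-1/(e^v-1)$. Its integral against $dt/t$ equals $\int_0^\infty(-f'(r))N(r)\,dr$, where
\[
N(r)=\int_r^\infty\frac{\ell(t-r)-\ell(t)}t\,dt=\int_1^\infty\big[\ell(r(y-1))-\ell(ry)\big]\frac{dy}y .
\]
The bracket lies between $0$ and $\log\frac y{y-1}$, so $N$ is bounded. Since $\partial_r\ell(ry)=-\beta(ry)/r$,
\begin{equation}\label{eqn_M}
-N'(r)=\int_1^\infty\frac{\beta(r(y-1))-\beta(ry)}{r}\,\frac{dy}y=M(r)\ge0 .
\end{equation}
The second equality uses $\int_r^\infty\beta(t)\,dt/t=\ell(r)$. Integration by parts now gives $\int(-f')N=N(0+)-\int fM$. Altogether,
\[
\int_0^\infty\Lambda_f(t)\frac{dt}t=\int_0^\infty f(s)K_H(s)\,ds-N(0+),
\]
and every term is finite. For $f(s)=e^{-s}$ the left side is $H_0$. Subtracting that case proves (\ref{eqn_tanH}).

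\section{Proof of Lemma \ref{lem_sign}}\label{app_sign}

The function $\beta(v)=\frac v2\coth\frac v2-\frac v2$ is decreasing and convex. Hence
\[
\frac{\beta(r(y-1))-\beta(ry)}r=\int_{y-1}^y-\beta'(ru)\,du
\]
is non-increasing in $r$. By (\ref{eqn_M}), so is $M$. The integral $\int_0^\infty\ell(v)\,dv/(s+v)$ decreases strictly from $\infty$ to $0$, and $0\le M(s)\le\zeta(2)/s^2$. This proves the statement about $K_H$.

Next write
\[
K_I(s)=\int_0^\infty\gamma(s+v)e^{-2v}\,dv,\qquad\gamma(x)=\frac{x}{(1-e^{-x})^2}.
\]
We have $\gamma'(x)\ge0$ exactly when $e^x-1\ge2x$, which holds for $x\ge1.3$. Thus $K_I$ increases to $\infty$ on $[1.3,\infty)$, and $K$ decreases strictly to $-\infty$ there. It remains to show that $K>0$ on $(0,1.3]$.

First, $c<1.4$, because
\[
H_0\le1+\log2+\tfrac12\log\tfrac32+\sum_{k\ge3}k^{-2}<2.291<1.4\,\zeta(2).
\]
Let $\phi(x)=x/(1-e^{-x})=x+\beta(x)$. This function is increasing, and $\phi(s+v)\le\phi(s)+v$. Also
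\[
\gamma(x)=\phi(x)+\frac{x}{4\sinh^2(x/2)}\le\phi(x)+\frac1x .
\]
These bounds give
\begin{equation}\label{eqn_Klower}
K(s)\ \ge\ 1+M(s)+\int_0^\infty\frac{\ell(v)-1.4e^{-2v}}{s+v}\,dv-1.4\Big(\frac{\phi(s)}2+\frac14\Big).
\end{equation}
The integrand is positive, since $\ell(v)\ge e^{-v}+\frac12e^{-2v}\ge\frac32e^{-2v}$. The right side of (\ref{eqn_Klower}) is therefore decreasing in $s$, and it suffices to check $s=1.3$.

For a non-negative function $\omega$ with $m_0=\int\omega$ and $m_1=\int v\,\omega(v)\,dv$, Cauchy--Schwarz gives
\[
\int_0^\infty\frac{\omega(v)}{s+v}\,dv\ge\frac{m_0^2}{sm_0+m_1}.
\]
For $\omega=\beta$ we have $(m_0,m_1)=(\zeta(2),2\zeta(3))$, and the bound at $s=1.3$ exceeds $0.595$. As $\ell(1.3)<0.319$, we get $M(1.3)>0.21$. For $\omega=\ell-1.4e^{-2v}$ we have $(m_0,m_1)=(\zeta(2)-0.7,\ \zeta(3)-0.35)$, and the bound exceeds $0.42$. Finally $\phi(1.3)<1.79$, so the subtracted term in (\ref{eqn_Klower}) is less than $1.61$. Hence
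\[
K(s)>1+0.21+0.42-1.61>0\qquad(0<s\le1.3).
\]

\section{Completion of the Proof of Theorem \ref{thm_fs}}\label{app_local}

\textbf{The finite window.} Fix the seed and put $t_z=s_0\tau_z$, so that $f_z(t_z)=e^{-s_0}$. We use
\begin{equation}\label{eqn_crude}
\sI_{f_z}(t)\le\min\{t,\ 2tf_z(t/2)\},\qquad t\sum_z\mu_zf_z(t)\le H(t).
\end{equation}
The first bound holds because $f_z\le1$ is decreasing, and the second is Lemma \ref{lem_entropy}. Divide the records into three groups.

{\em Early records, $t_z<a/2$.} Write $f_z(a/2)=e^{-R}$, where $R\ge s_0$. Lemma \ref{lem_ifra} gives $f_z(s)\le e^{-2Rs/a}$ for $s\ge a/2$. Hence
\[
\int_a^b\sI_{f_z}(t)\frac{dt}t\le4\int_{a/2}^\infty f_z(s)\,ds\le\frac4{s_0}\cdot\frac a2f_z(a/2).
\]
The sum over these records, with weights $\mu_z$, is at most $CH(a/2)$.

{\em Late records, $t_z>b$.} Here $\int_a^b\sI_{f_z}(t)\,dt/t\le b\le e^{s_0}bf_z(b)$. The weighted sum is at most $CH(b)$.

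{\em Middle records, $a/2\le t_z\le b$.} Use (\ref{eqn_one}) in the original time unit. Inside $[a,b]$, bound $\Lambda_f$ by $\sH_f$. Outside, use $\Lambda_f(x)\le2e^{s_0}h(e^{-x})\le C\min\{x^{1/2},x^{-1/2}\}$. This gives
\[
c\int_a^b\sI_{f_z}(t)\frac{dt}t\le\int_a^b\sH_{f_z}(t)\frac{dt}t+Ct_z\Big(\sqrt{a/t_z}+\sqrt{t_z/b}\Big).
\]
Let $T_j=2^{j-1}a$ for those $j\ge0$ with $T_j\le b$. If $T_j\le t_z<2T_j$, then $f_z(T_j)\ge e^{-s_0}$. By (\ref{eqn_crude}), the sum of $\mu_zt_z$ over such records is at most $2e^{s_0}H(T_j)$.

Add the three groups and apply Lemmas \ref{lem_fisher} and \ref{lem_entropy}:
\[
c\int_a^bI\frac{dt}t\le\int_a^bH\frac{dt}t+C\Big[H(a/2)+H(b)+\sum_j\Big(\sqrt{a/T_j}+\sqrt{T_j/b}\Big)H(T_j)\Big].
\]
The times and coefficients on the right do not depend on the seed, so we may average over it. The coefficients have a bounded sum. This proves (\ref{eqn_local}).

\medskip
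\noindent\textbf{The case of equality.} A bitmap with $n$ cells has integrals $nH_0$ and $nI_0$, so it gives equality.

Conversely, suppose equality holds for a fixed seed. Both integrals are finite, since $H(t)\le\sum_zh(e^{-\mu_zt})$. Thus every inequality in the proof of (\ref{eqn_global}) is tight. By (\ref{eqn_one}) and Lemma \ref{lem_sign}, each $f_z$ is an exponential.

Let $C_z$ be the set of records $y$ such that $z$ is not free in $\sigma(\{y\})$. Then $-f_z'(0)=\sum_{y\in C_z}\mu_y$, and so $f_z(t)=\Prob(S_t\cap C_z=\emptyset)$. If $z$ is free in $\sigma(S)$, then $S$ avoids $C_z$. The two events have equal probability, and every set $S$ has positive probability. Hence $z$ is free in $\sigma(S)$ exactly when $S\cap C_z=\emptyset$.

Now use tightness in Appendix \ref{app_entropy} on the event $X_s=\sigma(\emptyset)$. For almost every $v>0$, the law of $\sigma(S_v\cup\{z\})$ equals the law of $\sigma(S_v)$ given $S_v\cap C_z\ne\emptyset$. Letting $v\to0$ shows that $\sigma(\{y\})=\sigma(\{z\})$ for every $y\in C_z$. Any $y$ with this property clearly lies in $C_z$. So the sets $C_z$ form a partition into cells. The state determines which cells are met, through its free records. The cells that are met determine the state, by merging.

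\section{Proof of Lemma \ref{lem_cr}}\label{app_cr}

We may assume $L\ge\log6$, by enlarging $C$. The count $n_t=|S_t|$ is binomial. Its mean is $\nu(t)=D(1-e^{-t/D})$, which lies in $[t/2,t]$ for $t\le D$, and its variance is at most $\nu(t)$.

Let $\psi(t)=\E\hat F$ at time $t$, averaged over the seed and the input. The error guarantee gives $|\psi-\nu|\le\epsilon\nu$. For $a\le t\le b$ we have $\epsilon^2\nu\ge e^L/2$, and so
\[
\|\hat F-\nu\|_2\le\epsilon\|n_t\|_2+\|n_t-\nu\|_2\le\epsilon\nu+2\sqrt\nu\le\epsilon\nu\big(1+3e^{-L/2}\big).
\]
Since $\sum_x\dot p_t(x)=0$ for each seed, Cauchy--Schwarz gives $|t\psi'(t)|\le\|\hat F-\nu\|_2\sqrt{I(t)}$. Therefore
\[
\frac{t\psi'(t)}{\psi(t)}\le\frac{\epsilon(1+3e^{-L/2})}{1-\epsilon}\sqrt{I(t)} .
\]
The integral of the left side over $[a,b]$ against $dt/t$ is
\[
\log\frac{\psi(b)}{\psi(a)}\ge\log\frac{(1-\epsilon)b}{2(1+\epsilon)a}\ge L-\log6 .
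\]
By Cauchy--Schwarz once more,
\[
\frac1L\int_a^bI(t)\frac{dt}t\ge\frac{(1-\epsilon)^2\,(1-L^{-1}\log6)^2}{\epsilon^2\,(1+3e^{-L/2})^2}\ge\frac1{\epsilon^2}\Big(1-2\epsilon-\frac CL\Big).
\]
Mergeability was not used.

\section{Proof of Lemma \ref{lem_upper}}\label{app_upper}

The empty input gives the all-zero state, which gets its own codeword and the estimate $0$. Otherwise put $u_0=\log F_{(\alpha)}\in[0,\log U]$. By Borel--Cantelli, almost surely $Y_j=1$ for all sufficiently negative $j$ and $Y_j=0$ for all large $j$. There are countably many such sequences.

With $x_j=\rho_je^u$ and $\phi(x)=x/(1-e^{-x})$, the log-likelihood $\mathcal L(u)$ satisfies
\[
\mathcal L'(u)=\sum_j\big[Y_j\beta(x_j)-(1-Y_j)x_j\big]=\sum_j\phi(x_j)\big(Y_j-1+e^{-x_j}\big).
\]
This decreases strictly from $+\infty$ to $-\infty$. Let $\hat u$ be its zero, and put $\hat F=e^{\hat u}$.

All sums over $j$ below are $m$ times Riemann sums of mesh $1/m$ in $\log x$. Their terms decay at least exponentially in $|\log x|$, so the estimates are uniform in $u_0$. At $u=u_0+y/\sqrt m$, with $y$ fixed, $\mathcal L'(u)/\sqrt m$ has mean $-I_0y+o(1)$ and variance $I_0+o(1)$. The third absolute central moments of its terms sum to $O(m^{-1/2})$. Since $\hat u\le u$ exactly when $\mathcal L'(u)\le0$, Lyapunov's theorem shows that $\sqrt m(\hat u-u_0)$ tends in law to $N(0,1/I_0)$.

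For the tails, suppose $\hat u-u_0\ge y>0$ or $\hat u-u_0\le y<0$. By concavity, $\mathcal L(u_0+y)\ge\mathcal L(u_0)$. Markov's inequality for the square root of the likelihood ratio bounds this probability by the Hellinger affinity, which is at most
\[
\exp\Big(-\frac12\sum_j\big(e^{-x_j}-e^{-x_je^y}\big)^2\Big)\le\exp\big(-m\min\{y^2,|y|\}/C\big),\qquad x_j=\rho_je^{u_0}.
\]
For $|y|\le1$, the last step uses the $m$ terms with $1\le x_j<e$. For $|y|>1$, it uses the terms for which $1$ lies between $x_j$ and $x_je^y$. Thus $m(e^{\hat u-u_0}-1)^2$ has a bounded second moment for large $m$, and its mean tends to $1/I_0$.

To encode $Y$, name a point $\tilde u$ of the grid $\frac1m\mathbb Z\cap[0,\log U]$, and then give the Shannon codeword of $Y$ under the parameter $\tilde u$. Choose the shortest such description. Comparison with a grid point within $1/m$ of $u_0$ bounds the expected length by
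\[
\log_2(m\log U+1)+O(1)+\frac{(1+o(1))\,m}{\log2}\int_0^\infty h(e^{-x})\frac{dx}x ,
\]
which is the stated bound.

\section{Proof of Theorem \ref{thm_seq}}\label{app_seq}

Feed the keys in order of arrival, with $\mu_z=1/D$, and use the window (\ref{eqn_window}). For each seed the reachable states form a finite Markov chain, and they satisfy (\ref{eqn_free}). Indeed, if $x\oplus z=x$, then $z$ could have been inserted at $x$ without effect, so it must be ignored ever after. Lemma \ref{lem_entropy} therefore applies.

Put $V(t)=t\sum_z\mu_zf_z(t)$ and $W=\int_a^bV(t)\,dt/t$. Let $\bar B$ be the memory times $\log2$. After averaging over the seed, $V(t)\le H(t)\le\bar B$ for all $t$.

\medskip
\noindent\textbf{The information in the history.} The list of visited states is also a finite Markov chain, with the same free keys. Let $\tilde I$ be its Fisher information, and apply (\ref{eqn_var}) to this chain. The number $\E\,\mathcal Qg_s(X_s)=\sum_x\dot p_t(x)g(x)$ does not depend on $s$. By Cauchy--Schwarz, the integrand in (\ref{eqn_var}) is at least the square of this number times $s/V(s)$. As in Appendix \ref{app_fisher},
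\[
\tilde I(t)\le\frac{t^2}{\int_0^ts\,ds/V(s)}\le\frac4{t^2}\int_0^tsV(s)\,ds ,
\]
where the second step is Cauchy--Schwarz again. Averaging over the seed and integrating gives
\begin{equation}\label{eqn_history}
\int_a^b\tilde I(t)\frac{dt}t\le2W+\bar B .
\end{equation}
Lemma \ref{lem_cr} holds for $\tilde I$. It remains to bound $W$.

\medskip
\noindent\textbf{General sequential sketches.} Apply the log-sum inequality over $z$ in Lemma \ref{lem_entropy}. Then expand the logarithm and substitute $s=\theta t$. For each seed this gives
\[
H(t)\ge\sum_{k\ge1}\frac1k\int_0^1\theta^{k-1}V(t)^kV(\theta t)^{1-k}\,d\theta .
\]
The terms are non-negative, so we may average and integrate them one at a time. Use $u^kv^{1-k}\ge ku-(k-1)v$ and, after averaging over the seed,
\[
\int_a^bV(\theta t)\frac{dt}t\le W+\bar B\log(1/\theta).
\]
The $k$th term contributes at least $(W-\bar B)/k^2$. Hence $L\bar B\ge\zeta(2)(W-\bar B)$. With (\ref{eqn_history}) and Lemma \ref{lem_cr}, this proves the bound with $G=\zeta(2)/(2\log2)$.

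\medskip
\noindent\textbf{Mergeable sketches.} In the proof of (\ref{eqn_local}), replace $\sI_f(t)$ by $tf(t)$, both $K_I$ and $I_0$ by $1$, and $c$ by $H_0$. Then (\ref{eqn_tanI}) is an identity, and (\ref{eqn_crude}) still holds. By Lemma \ref{lem_sign}, $K_H-H_0$ changes sign once, from positive to negative. Its zero takes the place of $s_0$. No other property of $\sI_f$ was used, so
\[
H_0W\le\int_a^bH(t)\frac{dt}t+C\bar B\le(L+C)\bar B .
\]
With (\ref{eqn_history}) and Lemma \ref{lem_cr}, this proves the bound with $G=H_0/(2\log2)$.

\end{document}
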